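\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hex}{\mathsf{A}_2}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Maximal Theta Functions beyond Lattices]{Maximal Theta Functions beyond Lattices\\--\\The Hexagonal Lattice Solves the Gaussian Polarization Problem at High Density}
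\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place a Gaussian at every point of a planar configuration of given density, and ask for the minimum of the sum to be as large as possible. The hexagonal lattice is known to be the best lattice, and it is expected to be the best configuration. We prove this for all sufficiently high densities, with a threshold that does not depend on the competitor. Among periodic configurations, the hexagonal lattice is the only maximizer. As a consequence, we obtain the sharp bound for the coldest point of a flat torus heated by $N$ point sources, for all times beyond a constant multiple of $1/N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Sums of Gaussians over point sets lead to two basic extremal problems. The first is to minimize the energy, and it contains sphere packing as a limiting case. The second is to maximize the smallest value of the sum. It is called the polarization problem, and it contains sphere covering as a limiting case.

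In the plane, the first problem is now solved. Montgomery \cite{Mon} showed that the hexagonal lattice $\hex$ minimizes every Gaussian energy among lattices. Cohn and Kumar \cite{CK} conjectured that it does so among all periodic configurations. The analogous statements in dimensions 8 and 24 were proved in \cite{CKMRV}, and the planar one recently in \cite{OA1}. See \cite{FP} for uniqueness.

For the second problem, the planar results concern mainly lattices. B\'etermin and Faulhuber \cite{BF} proved that $\hex$ maximizes the lattice theta function shifted to the center of a cell, and they asked for versions of this maximality that hold among general point sets. With Steinerberger \cite{BFS}, they then replaced the center by the true minimum, which confirmed a conjecture of Hardin, Petrache and Saff \cite{HPS}. In this form the question makes sense for every configuration, and $\hex$ is expected to remain optimal. Faulhuber \cite{Fau} verified that it beats the honeycomb. On the real line, Faulhuber and Steinerberger \cite{FS} proved that equispaced points are optimal for a fixed Gaussian and a fixed period, once the density is high enough.

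In this work we solve the planar problem at high density. A \textit{configuration} is a locally finite family $X=(x_j)$ of points in $\R^2$, with repetitions allowed. It is \textit{periodic} if it is invariant under some lattice. For $\alpha>0$, its theta function and its polarization are
\begin{equation*}
\Theta_X(x;\alpha)=\sum_j e^{-\pi\alpha|x-x_j|^2}
\qquad\text{and}\qquad
P_\alpha(X)=\inf_{x\in\R^2}\Theta_X(x;\alpha).
\end{equation*}
We normalize $\hex$ to have density 1.

\begin{theorem}[Main Result]\label{thm_main}
There is an absolute constant $\alpha_0>0$ such that, for every $0<\alpha\le\alpha_0$ and every periodic configuration $X\subset\R^2$ of density 1,
\begin{equation*}
P_\alpha(X)\le P_\alpha(\hex).
\end{equation*}
Equality holds if and only if $X$ is a rotated and translated copy of $\hex$.
\end{theorem}

By scaling, for a fixed Gaussian $e^{-\pi\alpha|x|^2}$ the hexagonal lattice is optimal at every density $\rho\ge\alpha/\alpha_0$. The threshold depends neither on the period lattice nor on the number of points per period. For this reason, periodicity can be dropped.

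\begin{corollary}[Optimality among all configurations]\label{cor_all}
Let $0<\alpha\le\alpha_0$. If a configuration $X$ satisfies $\limsup_{r\to\infty}\#\{j:|x_j|\le r\}/(\pi r^2)\le 1$, then $P_\alpha(X)\le P_\alpha(\hex)$.
\end{corollary}

\begin{corollary}[The warmest cold spot]\label{cor_heat}
Let $p_\tau$ be the kernel of $e^{\tau\Delta}$ on any flat 2-dimensional torus of area 1. For any $N$ points $x_1,\dots,x_N$ and any $\tau\ge 1/(4\pi\alpha_0N)$,
\begin{equation*}
\min_x\frac1N\sum_{j=1}^N p_\tau(x-x_j)\le\sum_{m,n\in\Z}e^{-\frac{8\pi^2}{\sqrt3}\tau N(m^2+mn+n^2)}\cos\left(\tfrac{2\pi}{3}(m-n)\right).
\end{equation*}
Equality holds if and only if the points lift to a translated hexagonal lattice in the plane.
\end{corollary}

The constant $\alpha_0$ is not made explicit, and the range $\alpha>\alpha_0$ is not treated here.

Let us explain the difficulty. With $t=\pi/\alpha$ and $R^2=2/\sqrt3$, the function $\alpha\Theta_X$ has mean 1, while $\alpha P_\alpha(\hex)$ is about $1-3e^{-tR^2}$. The problem is thus decided on an exponentially small scale. At this accuracy, the value of $\Theta_X$ depends on the points up to a distance of order $t$, so an analysis of single Voronoi cells is not enough. Energy minimization bounds the variance of $\Theta_X$ from below. This does not determine the minimum, since the variance may come from rare high peaks.

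We bound the minimum by an average of $\Theta_X$ over the points $x_j+h$, where $h$ is a deep hole of a rotated copy of $\hex$. This requires a rotation that fits $X$ over distances of order $t$. The proof consists of three main lemmas. The first controls the local distance from $X$ to a hexagonal lattice. It uses the sharp Cohn--Elkies function constructed in \cite{OA2}, which is our only computer-assisted input. The second shows that changes of orientation are expensive, because all powers of the orientational order parameter are almost holomorphic. The third evaluates the average.

\subsection{Preliminaries and Notation}\label{sec_notation}
We identify $\R^2$ with $\C$ and put $\hex=R(\Z+e^{i\pi/3}\Z)$. Its dual lattice is $\hex^*=i\hex$. A \textit{crystal} is a set $\Gamma=z+e^{i\theta}\hex$. Its \textit{orientation} $\theta$ is defined modulo $\pi/3$, and $d$ denotes the distance in $\R/\frac\pi3\Z$. The \textit{holes} of $\Gamma$ are the centers of its smallest triangles. Let $H_\theta$ consist of the six holes of $e^{i\theta}\hex$ closest to the origin, and put
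\begin{equation*}
K_\theta(k)=\frac16\sum_{h\in H_\theta}e^{2\pi i k\cdot h}.
\end{equation*}

Until Section \ref{sec_cor}, $X$ is periodic of density 1 and $t=\pi/\alpha$ is large. We write $\mean{u}$ for the mean of a periodic function and $\Av_j$ for the average over the points of one period. Let
\begin{equation*}
\mu=\sum_j\delta_{x_j}=\sum_k\widehat\mu(k)e^{2\pi ik\cdot x},\qquad S(k)=|\widehat\mu(k)|^2,\qquad s=s(k)=t(R^2-|k|^2),
\end{equation*}
so that $\widehat\mu(0)=1$. The counting measure of a crystal $\Gamma$ is $\mu_\Gamma$. The Fourier multiplier with symbol $p$ is $p(D)$.

The local distance from $X$ to a crystal is
\begin{equation*}
e(x)=\min_\Gamma\|\mu-\mu_\Gamma\|_x,\qquad
\|\sigma\|_x=\sup\Big\{\Big|\int\varphi\,d\sigma\Big| : |\varphi|+|\nabla\varphi|\le(1+|\cdot-x|)^{-8}\Big\}.
\end{equation*}
The set of crystals is compact, so we may choose a minimizer $\Gamma(x)$ measurably and periodically. Its orientation is $\theta(x)$. We abbreviate $e_j=e(x_j)$ and $\theta_j=\theta(x_j)$.

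A small number $\delta>0$ is fixed in Section \ref{sec_known}. Let $\zeta_-+\zeta+\zeta_+=1$ be a smooth radial partition of unity whose members are supported in $|k|\le R-\delta$, in $||k|-R|\le2\delta$ and in $|k|\ge R+\delta$, respectively. We choose it so that $\zeta^{1/2}$ is smooth.

We also need a window of width $L=At$, where $A\ge1$ is a constant fixed in Section \ref{sec_shell}. Put $\chi=L^{-2}\chi_1(\cdot/L)$, where $\chi_1$ is even and
\begin{equation*}
\int\chi_1=1,\qquad \chi_1\asymp(1+|x|)^{-8},\qquad|\nabla\chi_1|\lesssim\chi_1,\qquad\operatorname{supp}\widehat\chi_1\subset B(0,1).
\end{equation*}
To obtain $\chi_1$, convolve $(1+|x|^2)^{-4}$ with a suitable non-negative band-limited Schwartz function.

The proof compares the following five quantities:
\begin{gather*}
\cD=\mean{e^2},\qquad \cV=\int\chi(z)\mean{d\big(\theta(\cdot+z),\theta(\cdot)\big)^2}dz,\\
\cL=\sum_{0<|k|\le R-\delta}S,\qquad\cM=\sum_k s\,\zeta S,\qquad\cE=\sum_k\min(s^2,|s|)\,\zeta S.
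\end{gather*}
They all vanish for a crystal, and only $\cM$ can be negative. The positive constants $c$ and $C$, and those implied by $\lesssim$ and $O(\cdot)$, never depend on $X$ or $t$. The meaning of ``$t$ large'' never depends on $X$.

\section{Auxiliary Technical Results}

\subsection{The hexagonal lattice and the Cohn--Elkies function}\label{sec_known}
Baernstein \cite{Bae} proved that, for every $\alpha>0$, the minimum of $\Theta_{\hex}(\cdot\,;\alpha)$ is attained at the holes. We also use the following result.

\begin{theorem}[OpenAI \cite{OA2}]\label{thm_cert}
There is a real radial Schwartz function $g$ on $\R^2$, with Fourier transform $f$, such that:
\begin{enumerate}[(i)]
\item $g(0)=f(0)=1$, $f\ge0$ everywhere, and $g(k)\le0$ for $|k|\ge R$;
\item on the circle $|k|=R$, $g$ vanishes and its radial derivative is negative;
\item $f(x)=0$ only if $|x|^2/R^2$ is a positive integer, and the zero at $|x|=R$ has order exactly two.
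\end{enumerate}
\end{theorem}

Part (i) is \cite[Thm.~1.1]{OA2} after rescaling, and (ii) is among the interpolation conditions in \cite[Sect.~2]{OA2}. Part (iii) comes from the sign analysis in \cite[Sect.~4--5]{OA2}, where the signs are certified after division by the prescribed zeros. We will apply $g$ in frequency space. For related work on spectral gaps of point configurations in dimensions 8 and 24, see \cite{CCV}.

\begin{lemma}\label{lem_K}
We have $K_\theta\le-\frac16$ on the circle $|k|=R$, and $K_\theta=-\frac12$ at the six shortest vectors of $e^{i\theta}\hex^*$.
\end{lemma}
\begin{proof}
On the circle, $3K_\theta=\sum_{n=1}^3\cos a_n$, where $a_n=\frac{4\pi}3\cos(\phi+\frac{2\pi n}3)$ for some angle $\phi$. At the shortest dual vectors, each $a_n$ is $\pm\frac{2\pi}3$ or $\pm\frac{4\pi}3$. This gives the second claim. Since $\sum a_n=0$, we also have $3K_\theta=-1+4\prod\cos(a_n/2)$. Order the $a_n$ by decreasing modulus. Then $\frac{2\pi}{\sqrt3}\le|a_1|\le\frac{4\pi}3$, $|a_2|\le\frac{2\pi}{\sqrt3}$ and $|a_3|\le\frac{2\pi}3$. The three cosines lie in $[-\frac12,0]$, $[-\frac14,1]$ and $[\frac12,1]$, so their product is at most $\frac18$.
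\end{proof}

By Theorem \ref{thm_cert}(ii), there are $\kappa,C_0>0$ with $g(k)\le\kappa(R^2-|k|^2)+C_0(R^2-|k|^2)^2$ near the circle $|k|=R$. We fix $\delta<R/10$ so small that, for $||k|-R|\le4\delta$, this inequality holds together with
\begin{equation}\label{eq_delta}
K_\theta(k)\le-\tfrac1{10}\qquad\text{and}\qquad C_0\big|R^2-|k|^2\big|\le\tfrac\kappa8.
\end{equation}

\subsection{Results on the local distance to a crystal}

\begin{lemma}\label{lem_e}
The following statements hold for all $x,x'\in\R^2$.
\begin{enumerate}[(a)]
\item We have $e(x')\le(1+|x-x'|)^8e(x)$ and $\mu(B(x,1))\lesssim1+e(x)$. For a Schwartz function $p$, $|p(D)(\mu-\mu_{\Gamma(x)})(x)|$ is at most $e(x)$ times a fixed Schwartz seminorm of $p$.
\item If $r\ge1$ and $r^8e(x)\le c$, then on $B(x,r)$ the points of $X$ and of $\Gamma(x)$ correspond one to one, with displacements $O(r^8e(x))$.
\item We have $d(\theta(x),\theta(x'))\lesssim(1+|x-x'|)^8e(x)$.
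\item We have $\cL\lesssim\cD$ and $\Av_j\min(e_j,e_j^2)\lesssim\cD$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the definition. For (b), bump functions supported away from $\Gamma(x)$ show that all points of $X$ in $B(x,r+1)$ are within $\frac1{10}$ of $\Gamma(x)$. A bump around a point of $\Gamma(x)$ shows that exactly one point of $X$ is near it. The same bump times a linear function bounds the displacement. Applying this to two crystals shows that their orientations differ by $O(\|\mu_\Gamma-\mu_{\Gamma'}\|_{x'})$, which gives (c).

For the first claim of (d), use (a) with a symbol that equals 1 for $|k|\le R-\delta$ and is supported in $|k|<R$. For the second, (a) bounds the average by $C\mean{(1+e)\min(e,e^2)}\le2C\cD$.
\end{proof}

The next lemma says that first-order terms cancel on average, although the orientation may vary. Cancellations of this kind are familiar from crystallization proofs such as \cite{Theil}.

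\begin{lemma}\label{lem_null}
Let $p$ range over a bounded set of Schwartz functions that are invariant under the twelve linear symmetries of $\hex$. Then
\begin{equation}\label{eq_null}
\Av_j\sum_l p\big(e^{-i\theta_j}(x_l-x_j)\big)-\sum_{\lambda\in\hex}p(\lambda)=O(\cD).
\end{equation}
\end{lemma}
\begin{proof}
A \textit{flag} is a pair $(j,\vartheta)$ with $\vartheta\in\R/2\pi\Z$ and $\vartheta\equiv\theta_j$ modulo $\pi/3$. We write $\mathbb E$ for the average over the flags of one period. For $\lambda\in\hex$, call a flag $\lambda$-good if $e_j\le c(1+|\lambda|)^{-10}$. For such a flag, Lemma \ref{lem_e} gives a unique flag $\pi_\lambda(j,\vartheta)=(l,\vartheta')$ for which
\begin{equation*}
U_\lambda=e^{-i\vartheta}(x_l-x_j)-\lambda\qquad\text{and}\qquad\tau_\lambda=\vartheta'-\vartheta
\end{equation*}
are $O((1+|\lambda|)^8e_j)$. For all other flags, put $U_\lambda=\tau_\lambda=0$. By Lemma \ref{lem_e}(d), their proportion is $O((1+|\lambda|)^{20}\cD)$. The map $\pi_\lambda$ is injective, because $x_j$ is the only point of $X$ near $x_l-e^{i\vartheta'}\lambda$. Hence it preserves averages of bounded functions up to an error of that order.

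If $e_j\le c'(1+|\lambda|+|\lambda'|)^{-20}$, then
\begin{equation*}
\tau_{\lambda+\lambda'}=\tau_\lambda+\tau_{\lambda'}\circ\pi_\lambda,\qquad
U_{\lambda+\lambda'}=U_\lambda+e^{i\tau_\lambda}(\lambda'+U_{\lambda'}\circ\pi_\lambda)-\lambda'.
\end{equation*}
Let $\approx$ denote equality up to $\cD$ times a fixed polynomial in $|\lambda|$ and $|\lambda'|$. Averaging gives
\begin{equation*}
\mathbb E\tau_{\lambda+\lambda'}\approx\mathbb E\tau_\lambda+\mathbb E\tau_{\lambda'},\qquad
\mathbb EU_{\lambda+\lambda'}\approx\mathbb EU_\lambda+\mathbb EU_{\lambda'}+i\lambda'\,\mathbb E\tau_\lambda.
\end{equation*}
Rotating the flags shows that $\mathbb E\tau_{-\lambda}=\mathbb E\tau_\lambda$ and $\mathbb EU_{e^{i\pi/3}\lambda}=e^{i\pi/3}\mathbb EU_\lambda$. The choice $\lambda'=-\lambda$ now gives $\mathbb E\tau_\lambda\approx0$. Writing $\lambda$ as a sum of shortest vectors, we get $\mathbb EU_\lambda\approx z\lambda$ with $z=\mathbb EU_R/R$.

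By Taylor's formula, the sum over $l$ in \eqref{eq_null} equals
\begin{equation*}
\sum_\lambda p(\lambda)+\sum_\lambda\nabla p(\lambda)\cdot U_\lambda+O\big(\min(e_j,e_j^2)\big).
\end{equation*}
Here the points at distance more than $c\,e_j^{-1/10}$ from $x_j$ are absorbed in the error, by Lemma \ref{lem_e}(a) and the decay of $p$. Reflection symmetry gives $\sum\nabla p(\lambda)\cdot i\lambda=0$. So the left side of \eqref{eq_null} is
\begin{equation*}
(\operatorname{Re}z)\sum_\lambda\lambda\cdot\nabla p(\lambda)+O(\cD).
\end{equation*}
Finally, take a radial $p$ with $\widehat p(0)=1$ and $\operatorname{supp}\widehat p\subset B(0,R/2)$. For this $p$, the left side of \eqref{eq_null} is $\sum_{k\ne0}\widehat p\,S=O(\cL)$, and Poisson summation gives $\sum\lambda\cdot\nabla p(\lambda)=-2$. Therefore $\operatorname{Re}z=O(\cD)$.
\end{proof}

\subsection{Results on localized Fourier multipliers}
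We say that a smooth symbol has \textit{size} $\sigma$ if its derivatives of order $n$ are bounded by $\sigma L^n$ for $0\le n\le20$. We only apply such symbols to trigonometric polynomials $u$ with spectrum in $B(0,2R)$, so the bounds are only required on $B(0,3R)$. For a symbol of two variables, put
\begin{equation*}
Q_p[u](y)=\sum_{k,k'}p(k,k')\,\widehat\chi(k-k')\,e^{2\pi i(k-k')\cdot y}\,\widehat u(k)\overline{\widehat u(k')}.
\end{equation*}
If $p=p_1(k)p_2(k')$ with $p_2$ real, then $Q_p[u]=\chi*\big(p_1(D)u\cdot\overline{p_2(D)u}\big)$.

\begin{lemma}\label{lem_symbol}
The following estimates hold pointwise, with absolute constants.
\begin{enumerate}[(a)]
\item If $p(k)$ has size $\sigma$, then $\chi*|p(D)u|^2\lesssim\sigma^2\,\chi*|u|^2$.
\item If $p(k,k')$ has size $\sigma$ on $\{|k-k'|\le2/L\}$, then $|Q_p[u]|\lesssim\sigma\,\chi*|u|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
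After a translation and a dilation by $L$, the number $(\chi*|u|^2)(y)^{1/2}$ is comparable to the norm of $\widehat u$ in the Sobolev space $H^{-4}$. Functions with four bounded derivatives multiply this space into itself, which proves (a).

For (b), cut $p$ off smoothly to $|k-k'|<2/L$, without changing it where $\widehat\chi(k-k')\neq0$. Expand the result in a Fourier series in $k-k'$:
\begin{equation*}
p(k,k')=\sum_{n\in\Z^2}p_n(k)e^{2\pi i(k-k')\cdot Ln/4}\qquad(|k-k'|\le1/L).
\end{equation*}
The bound (a) holds for $p_n$ with $C\sigma(1+|n|)^{-11}$ in place of $\sigma$. The $n$-th term contributes $\chi*(p_n(D)u\cdot\overline u)(y+Ln/4)$, and $\chi(\cdot+Ln/4)\lesssim(1+|n|)^8\chi$. Apply the Cauchy--Schwarz inequality and sum over $n$.
\end{proof}

\section{The first main lemma}

\begin{lemma}[First Main Lemma]\label{lem_main1}
For large $t$, we have $\cM\ge c\,t\cD-\frac18\cE-Ct\cL$.
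\end{lemma}
\begin{proof}
Let $f$ and $g$ be as in Theorem \ref{thm_cert}. Since $f(0)=g(0)$, Poisson summation gives
\begin{equation*}
\cF:=\Av_j\sum_{l\ne j}f(x_l-x_j)=\sum_{k\ne0}gS\le\sum_kg\,\zeta S+C\cL.
\end{equation*}
By \eqref{eq_delta}, we have $tg\le\kappa s+\frac\kappa8\min(s^2,|s|)$ on the support of $\zeta$ once $t\ge8C_0/\kappa$. Hence $t\cF\le\kappa(\cM+\frac18\cE)+Ct\cL$. It remains to prove that $\cD\lesssim\cF+\cL$.

Fix a Schwartz function $\varphi>0$ with integral 1 and spectrum in $B(0,R/2)$. Put
\begin{equation*}
G(x)=\sum_j\frac{\sum_{l\ne j}f(x_l-x_j)}{(1+|x_j-x|)^3}+\int\frac{|\varphi*\mu(z)-1|^2}{(1+|z-x|)^3}\,dz.
\end{equation*}
Then $\mean G\lesssim\cF+\cL$, so it suffices to show that $e^2\lesssim G$. We have
\begin{equation}\label{eq_G}
G(z)\le(1+|z-x|)^3G(x)\qquad\text{and}\qquad\mu(B(z,1))\lesssim1+G(z)^{1/2}.
\end{equation}
It follows that $e\lesssim1+G^{1/2}$, and only small values of $G(x)$ need to be considered.

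\textit{First step: $e(x)\to0$ as $G(x)\to0$, uniformly in $X$.} Take a sequence of configurations with $G(0)\to0$. By \eqref{eq_G}, a subsequence converges in $\|\cdot\|_0$ to a configuration $X_\infty$. It satisfies $\varphi*\mu_\infty=1$ and $f(x_l-x_j)=0$ for $l\ne j$. Thus its points are distinct, they are not collinear, and their squared distances lie in $R^2\Z$.

We now argue as in \cite[Sect.~8]{CE}. On the group generated by the differences of these points, the bilinear form $2R^{-2}u\cdot u'$ is integral and even. So this group is a lattice, and its covolume is $\frac{R^2}2\sqrt{4ac-b^2}$ with integers $a,b,c$. This is at least 1, with equality only for a hexagonal lattice. Now $X_\infty$ lies in a translate of this lattice, and $\varphi*\mu_\infty=1$ with $\varphi>0$. Hence the covolume is 1 and no point is missing. So $X_\infty$ is a crystal.

\textit{Second step: the linear bound.} Let $G(x)>0$ be small and let $1\le r\le r_1:=G(x)^{-1/8}$. By \eqref{eq_G} and the first step, $e$ is small on $B(x,r+20)$. There, the points of $X$ are the vertices of a tiling by almost equilateral triangles. As the zero of $f$ at $R$ has order two, all sides have length $R+O(\varepsilon)$, where $\varepsilon=r^{3/2}G(x)^{1/2}$.

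A triangle is determined by its sides. So on each disc $B(z,10)$ with $|z-x|\le r$, the configuration is within $O(\varepsilon)$ of some crystal. If two centers are at distance at most 1, their crystals differ by $O(\varepsilon)$, both in orientation and in position near these centers. Let $\Gamma$ be the crystal obtained for $z=x$ and $r=1$. Summing along segments, we find that $X$ and $\Gamma$ correspond one to one on $B(x,r)$, with displacements $O(r^2\varepsilon)=O(r^{7/2}G(x)^{1/2})$. Outside $B(x,r_1)$ we use \eqref{eq_G}. Altogether,
\begin{equation*}
e(x)\lesssim G(x)^{1/2}\int_1^{\infty}r^{7/2-8}\,r\,dr+\int_{r_1}^\infty r^{3/2-8}\,r\,dr\lesssim G(x)^{1/2}.\qedhere
\end{equation*}
\end{proof}

\section{The second main lemma}

Lemma \ref{lem_main1} provides a gain of order $t\cD$. This alone cannot pay for changes of orientation. In a polycrystal, the grain boundaries occupy a fraction $\cD$ of the plane, and $\cV$ is of order $t\cD$ as well. The arbitrarily small factor in the next lemma is therefore essential. We obtain it from the powers of the order parameter $e^{6i\theta}$, which is known from the theory of melting \cite{HN}.

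\begin{lemma}[Second Main Lemma]\label{lem_main2}
For every $\eta>0$ there is $C_\eta$ such that $\cV\le\eta\cE+C_\eta\cD$ for large $t$.
\end{lemma}
\begin{proof}
Put $\psi_n=e^{6in\theta}$ and $W(\ell)=\sum_k\min\big(\ell^2(|k|-R)^2,1\big)\zeta S$.

\textit{First step.} We claim that, for $n\ge1$, $\ell\ge1/\delta$ and $|z|\le\ell$,
\begin{equation}\label{eq_psi}
\mean{|\psi_n(\cdot+z)-\psi_n|^2}\le C\,W(\ell)+C_n\cD,
\end{equation}
where $C$ does not depend on $n$, and neither constant depends on $\ell$.

Regard $k$ as a complex number. For $m\in\Z$, let
\begin{equation*}
F_m(x)=\sum_{||k|-R|\le1/\ell}\Big(\frac k{|k|}\Big)^m\widehat\mu(k)e^{2\pi ik\cdot x}.
\end{equation*}
Let $F_m^0(x)$ be the same expression for the crystal $\Gamma(x)$. It has six terms, so $|F^0_m|\le6$. We compare both functions with $((k/|k|)^m\zeta)(D)\mu$ and obtain
\begin{equation*}
\mean{|F_m-F_m^0|^2}\le2W(\ell)+C_m\cD,\qquad\mean{\big|\ell(|D|-R)F_m\big|^2}\le W(\ell).
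\end{equation*}
Call a function \textit{small} if it is a sum $u'+u''$ of bounded periodic functions such that $\mean{|u'|^2}+\mean{|u''|}$ obeys a bound of the form \eqref{eq_psi}. Set
\begin{equation*}
\Psi=\sum_{m=0}^5F_{m+6n}\overline{F_m},\qquad\Psi'=\sum_{m=0}^5F_{m+6n+1}\overline{F_{m-1}}.
\end{equation*}
With $F^0$ in place of $F$, orthogonality of the sixth roots of unity gives the values $36(-1)^n\psi_n$ and $0$. Hence $\Psi-36(-1)^n\psi_n$ and $\Psi'$ are small.

Let $\partial_+$ and $\partial_-$ be the first-order differential operators with symbols $k$ and $\overline k$. Then $\partial_\pm F_m=|D|F_{m\pm1}$ and $\partial_\pm\overline{F_m}=-\overline{|D|F_{m\mp1}}$. With $m'=m+6n$, this gives
\begin{align*}
\partial_+(F_{m'}\overline{F_m})+\partial_-(F_{m'+1}\overline{F_{m-1}})
={}&(|D|F_{m'+1})\overline{F_m}-F_{m'+1}\overline{|D|F_m}\\
&+(|D|F_{m'})\overline{F_{m-1}}-F_{m'}\overline{|D|F_{m-1}}.
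\end{align*}
The right side does not change if $|D|$ is replaced by $|D|-R$. Therefore
\begin{equation}\label{eq_CR}
\partial_+\Psi+\partial_-\Psi'=u/\ell,
\end{equation}
where $u$ is small and has mean zero.

Let $\cS$ be the Beurling transform, with symbol $\overline k/k$ for $k\ne0$ and $0$ for $k=0$. Since $2k\cdot z=k\overline z+\overline kz$, equation \eqref{eq_CR} yields
\begin{equation*}
\Psi(\cdot+z)-\Psi=\frac{\pi i}\ell(\overline z+z\cS)\int_0^1u(\cdot+rz)\,dr-\cS\big(\Psi'(\cdot+z)-\Psi'\big).
\end{equation*}
Thus $\psi_n(\cdot+z)-\psi_n=u_1+\cS u_2$ with $u_1$ and $u_2$ small.

The operator $\cS$ is a contraction on $L^2$, and it is of weak type $(1,1)$ on $\R^2$ \cite[Chap.~II]{Stein}. The weak bound passes to every flat torus with a uniform constant. Indeed, let $u$ be a trigonometric polynomial of mean zero and $\varphi$ a bump function. Then $\cS(\varphi(\cdot/r)u)-\varphi(\cdot/r)\cS u\to0$ uniformly as $r\to\infty$, and general $u\in L^2$ follow by approximation. Finally, a function $u$ of weak $L^1$ norm $\varepsilon$ satisfies $\mean{\min(1,|u|^2)}\le2\varepsilon$. As $|\psi_n|=1$, this proves \eqref{eq_psi}.

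\textit{Second step.} Let $M=4^j$ with $1\le j\le J$. For $0\le d\le\pi/6$ we have the elementary inequality
\begin{equation*}
\min(1,Md^2)\lesssim2^{-j}\sum_{n=1}^{2^j}|e^{6ind}-1|^2.
\end{equation*}
Divide a vector $z$ with $|z|\le L$ into $M$ equal steps. If $d_1,\dots,d_M$ are the changes of orientation along these steps, the square of the total change is at most
\begin{equation*}
\min\Big(1,M\sum_md_m^2\Big)\le\sum_m\min(1,Md_m^2).
\end{equation*}
Once $L/4^J\ge1/\delta$, we may use \eqref{eq_psi} with $\ell=L/M$. We get
\begin{equation*}
\mean{d(\theta(\cdot+z),\theta)^2}\le C\,4^jW(4^{-j}L)+C_J\cD.
\end{equation*}
For $r\ge0$ we have $\sum_{j\ge1}4^j\min(16^{-j}r^2,1)\lesssim\min(r^2,r)$. We apply this with $r=L||k|-R|\lesssim A|s|$ and average over $1\le j\le J$. The result is
\begin{equation*}
\sup_{|z|\le L}\mean{d(\theta(\cdot+z),\theta)^2}\le\frac{CA^2}J\,\cE+C_J\cD.
\end{equation*}
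By the triangle inequality, the same bound holds for all $z$ with an extra factor $(1+|z|/L)^2$. Integrate against $\chi$ and take $J$ large.
\end{proof}

\section{The third main lemma}

The first two main lemmas hold for every periodic configuration. Now the polarization enters.

\begin{lemma}[Third Main Lemma]\label{lem_main3}
The constant $A$ can be chosen so that the following holds for large $t$. If $P_\alpha(X)\ge P_\alpha(\hex)$ and every unit disc contains at most $t^3$ points of $X$, then
\begin{equation*}
\cM+\tfrac14\cE+t^{3/2}\cL\le C(\cD+\cV).
\end{equation*}
\end{lemma}

We assume these hypotheses throughout the section. By Poisson summation,
\begin{equation*}
w:=\alpha e^{tR^2}\big(\Theta_X(\cdot\,;\alpha)-P_\alpha(\hex)\big)=a+e^s(D)(\mu-1)\ge0,
\end{equation*}
where the constant $a$ tends to 3 as $t\to\infty$. We split $w=w_0+w_1+w_2$ with
\begin{equation*}
w_0=a+(\zeta+\zeta_+e^s)(D)\mu,\qquad w_1=((e^s-1)\zeta)(D)\mu,\qquad w_2=(\zeta_-e^s)(D)(\mu-1).
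\end{equation*}
The symbol $\zeta+\zeta_+e^s$ stays in a bounded set of Schwartz functions. Let $w_\Gamma$ be the function $w$ for a crystal $\Gamma$. In that case $w_1=w_2=0$. So the derivatives of $w_\Gamma$ are bounded uniformly in $t$. By Baernstein's theorem, $w_\Gamma$ and $\nabla w_\Gamma$ vanish at the holes of $\Gamma$.

Our test quantity is
\begin{equation}\label{eq_T}
T(y)=\frac16\sum_j\sum_{h\in H_{\theta(y)}}\chi(x_j+h-y)\,w(x_j+h)=\chi*\big(w\,K_{\theta(y)}(D)\mu\big)(y)\ge0.
\end{equation}
In the last expression the orientation $\theta(y)$ is frozen during the convolution. We write $T=T_0+T_1+T_2$ according to the splitting of $w$.

\subsection{Removing the peaks}
Let $I(x)=\int_{B(x,1)}w$. The \textit{heavy set} $\cH$ is the union of the discs $B\big(x,L(t^{-10}I(x))^{1/2}\big)$ over all $x$ with $I(x)>t^{10}$. Points outside $\cH$ are \textit{light}. We put
\begin{equation*}
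\beta=\mean{1_\cH},\qquad\mean u_*=\mean{(1-1_\cH)u},\qquad\cT=\mean T_*\ge0.
\end{equation*}
Each of these discs $B$ has radius at least $L$, so $\int_B\chi*w\gtrsim I(x)\gtrsim t^{10}L^{-2}|B|$. By the Vitali covering lemma, $\mean{1_\cH\,\chi*w}\gtrsim t^8\beta$. The function $\chi*w_2=\chi*w-a$ has mean zero. Hence, for large $t$,
\begin{equation}\label{eq_surplus}
\mean{\chi*w_2}_*\le-c\,t^8\beta.
\end{equation}
This gain will pay for all errors made on $\cH$.

If $y$ is light, then $I(x)\le t^{10}(1+|x-y|)^2$ for all $x$. Since $w\ge0$ and $w=(\zeta_-+\zeta)(D)w+(\zeta_+e^s)(D)\mu$, it follows that
\begin{equation}\label{eq_growth}
w(x)+|\nabla w(x)|+|\nabla^2w(x)|\lesssim t^{10}(1+|x-y|)^2.
\end{equation}

\subsection{The low frequencies}
Let $\widetilde\zeta_-$ be a smooth radial cutoff that equals 1 for $|k|\le R-\delta/2$ and is supported in $|k|\le R-\delta/4$. Put
\begin{equation*}
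v=(\widetilde\zeta_-e^{s/2})(D)(\mu-1)=(\widetilde\zeta_-e^{-s/2})(D)(w-a),\qquad\cU=\mean{\chi*|v|^2}_*.
\end{equation*}

\begin{lemma}\label{lem_low}
We have $\cU\lesssim e^{-ct}(\cT+\cD+\beta)$. Moreover,
\begin{equation*}
\cL\lesssim\cU+t^6\beta\qquad\text{and}\qquad\mean{T_2}_*\le C\cU-c\,t^8\beta.
\end{equation*}
\end{lemma}
\begin{proof}
The main point is the estimate
\begin{equation}\label{eq_sample}
|v(y)|\lesssim e^{-ct}\varepsilon,\qquad\varepsilon:=\big(T(y)+e(y)^2\big)^{1/2},\qquad y\text{ light}.
\end{equation}
We prove it by recovering $v(y)$ from the values and gradients of $w$ at the holes of $\Gamma=\Gamma(y)$. After a rigid motion, $y=0$ and $\Gamma=z+\hex$ with $|z|\le1$. The holes are $z\pm h+\hex$ for a fixed $h\in H_0$.

\textit{First step: the data are small.} Let $o$ be a hole and $r=2+|o|$. We claim that
\begin{equation}\label{eq_data}
w(o)+|\nabla w(o)|\lesssim(tr)^C\varepsilon.
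\end{equation}
If $r^8e(0)>c$, this follows from \eqref{eq_growth}. Otherwise, Lemma \ref{lem_e}(b) shows that one of the test points $o'$ in \eqref{eq_T} is within $O(r^8e(0))$ of $o$. All terms of \eqref{eq_T} are non-negative, so $w(o')\lesssim L^2r^8T(0)$. Since $w\ge0$, Taylor's formula and \eqref{eq_growth} give $w(o')+|\nabla w(o')|\lesssim(t^{10}r^2w(o'))^{1/2}$. Passing from $o'$ to $o$ with \eqref{eq_growth} proves \eqref{eq_data}.

\textit{Second step: a linear independence.} Let $k_0\notin\hex^*$. We claim that the vectors
\begin{equation}\label{eq_vectors}
\Big(e^{2\pi ik\cdot(z+h)}(1,k),\ e^{2\pi ik\cdot(z-h)}(1,k)\Big)\in\C^3\times\C^3,\qquad k\in k_0+\hex^*,\quad|k|\le R,
\end{equation}
are linearly independent. The origin lies in a closed triangle $k_1k_2k_3$ of the shifted lattice $k_0+\hex^*$, and it is not a vertex. The points with $|k|\le R$ are these three vertices and at most one of their mirror images in the opposite sides. Indeed, two such images are at distance $2R$ and have a vertex as their midpoint. We may assume that the only possible fourth point is $k_4=k_2+k_3-k_1$.

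The cube root of unity $e^{2\pi i(k-k_0)\cdot h}$ takes three different values on $\{k_1,k_4\}$, $\{k_2\}$ and $\{k_3\}$. Consider a linear relation among the vectors \eqref{eq_vectors}, and absorb the factors $e^{2\pi ik\cdot z}$ in its coefficients $c_n$. The relation then says that
\begin{equation*}
c_1(1,k_1)+c_4(1,k_4)=c_2(1,k_2)=c_3(1,k_3).
\end{equation*}
This forces $c_2=c_3=0$, and then $c_1=c_4=0$.

\textit{Third step: reconstruction.} Consider functionals $\sigma(u)=\sum_o\big(a_ou(o)+b_o\cdot\nabla u(o)\big)$, where $o$ runs over the holes and the coefficients decrease rapidly. Their symbols $\widetilde\sigma(k)=\sigma(e^{2\pi ik\cdot x})$ are exactly the functions
\begin{equation*}
\sum_\pm e^{2\pi ik\cdot(z\pm h)}\big(a_\pm(k)+k\cdot b_\pm(k)\big),
\end{equation*}
with $a_\pm$ and $b_\pm$ smooth and $\hex^*$-periodic. Put $p=\widetilde\zeta_-e^{-s/2}$. Every Schwartz seminorm of $p$ is $O(e^{-ct})$. We have $v=p(D)(w-w_\Gamma)$ and $\sigma(w_\Gamma)=0$, so
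\begin{equation*}
v(0)=\sigma(w)+\big((p-\widetilde\sigma)e^s\big)(D)(\mu-\mu_\Gamma)(0).
\end{equation*}
In view of \eqref{eq_data} and Lemma \ref{lem_e}(a), it suffices to find $\sigma$ such that all derivatives of $a_\pm$ and $b_\pm$, and all Schwartz seminorms of $(p-\widetilde\sigma)e^s$, are $O(e^{-ct})$. We split $p$ by a fixed finite partition of unity and treat each piece $p'$ separately.

One piece is supported in $|k|\le R/5$. For it, take $\widetilde\sigma(k)=\sum_{\xi\in\hex^*}e^{2\pi i\xi\cdot(z+h)}p'(k-\xi)$. Up to powers of $t$, its derivatives are $O(e^{-0.48tR^2})$. The difference $p'-\widetilde\sigma$ is supported in $|k|\ge4R/5$, where $e^s\le e^{0.36tR^2}$. So this piece is as required.

Every other piece is supported in a small disc around some $k_0$ with $0<|k_0|<R$. By the second step, on this disc and its translates we can solve smoothly for $a_\pm,b_\pm$ so that $\widetilde\sigma=p'$ on all of $\{|k|\le R\}$. The solutions are periodizations of $p'$ times fixed smooth functions. On the support of $p'-\widetilde\sigma$ we have $s\le0$. This proves \eqref{eq_sample}.

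\textit{Fourth step: averaging.} In $\cU=\mean{\int\chi(x-\cdot)|v(x)|^2dx}_*$, we use \eqref{eq_sample} for light $x$. For heavy $x$ and light $y$, \eqref{eq_growth} gives $|v(x)|^2\lesssim e^{-ct}(1+|x-y|)^4$. Since $\int\chi(x)(1+|x|)^4dx\lesssim L^4$, the first claim follows.

The function $\chi*|\widetilde\zeta_-(D)(\mu-1)|^2$ has mean at least $\cL$. It is $O(\chi*|v|^2)$ by Lemma \ref{lem_symbol}(a), and it is $O(t^6)$ everywhere. This gives the second claim. Finally, $T_2(y)=\chi*w_2(y)+Q_p[v](y)$, where now
\begin{equation*}
p(k,k')=\zeta_-(k)\,e^{(s(k)-s(k'))/2}K_{\theta(y)}(k').
\end{equation*}
This symbol has size $O(1)$ for $|k-k'|\le2/L$. So Lemma \ref{lem_symbol}(b) and \eqref{eq_surplus} give the third claim.
\end{proof}

\subsection{The regular part}

\begin{lemma}\label{lem_reg}
We have $|\mean{T_0}_*|\lesssim\cD+\cV+t^6\beta$.
\end{lemma}
\begin{proof}
Since $|T_0|\lesssim t^6$, it suffices to estimate $\mean{T_0}$. On $B(x_j,1)$, the function $w_0-w_{\Gamma(x_j)}$ and its first two derivatives are $O(e_j)$. For $h\in H_{\theta_j}$, the point $x_j+h$ is within $O(e_j)$ of a hole of $\Gamma(x_j)$. Hence $w_0$ and $\nabla w_0$ are $O(e_j)$ at $x_j+h$.

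Let $d=d(\theta_j,\theta(y))$, and let $h'\in H_{\theta(y)}$ arise from $h$ by the rotation through $\pm d$. Then
\begin{equation*}
\chi(x_j+h'-y)w_0(x_j+h')=\chi(x_j+h-y)w_0(x_j+h)+O\big(\chi(x_j-y)(e_jd+d^2)\big).
\end{equation*}
We integrate over $y$ and average over $h$ and $j$. By Lemma \ref{lem_e}, the errors contribute $O(\cD+\cV)$ from the points with $e_j\le1$, and $O(\cD)$ from the others. The main terms give
\begin{equation*}
a+\Av_j\sum_lp\big(e^{-i\theta_j}(x_l-x_j)\big),\qquad\widehat p=K_0\cdot(\zeta+\zeta_+e^s).
\end{equation*}
This expression vanishes for $X=\hex$. By Lemma \ref{lem_null}, it is $O(\cD)$.
\end{proof}

\subsection{The first shell}\label{sec_shell}
The gain comes from the convexity of the exponential, in the form
\begin{equation}\label{eq_convex}
e^s-1\ge s+\tfrac13\min(s^2,|s|).
\end{equation}

\begin{lemma}\label{lem_shell}
If $A$ is a sufficiently large constant, then for large $t$
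\begin{equation*}
\mean{T_1}_*\le-\tfrac12\cM-\tfrac18\cE+C(\cD+\cV+\cU+t^7\beta).
\end{equation*}
\end{lemma}
\begin{proof}
Let $F=\widetilde\zeta(D)\mu$, where the smooth radial cutoff $\widetilde\zeta$ equals 1 for $||k|-R|\le3\delta$ and is supported in $||k|-R|\le4\delta$. Then $|F|\lesssim t^3$. As $\widehat\chi$ has small support, we may replace $\mu$ by $F$ throughout the definition of $T_1$.

Let $b\ge3$ be a constant to be chosen. Let $\omega(s)$ be a translate of a fixed smooth step function, rising from 0 to 1 on $[b,b+1]$. Let $\Phi(s)$ be smooth and positive, constant for $s\le1$, and equal to $e^s-1$ for $s\ge2$. We regard both as functions of $k$. Then
\begin{equation*}
(e^s-1)\zeta=q+\Phi\rho^2,\qquad q=(e^s-1)(1-\omega^2)\zeta,\qquad\rho=\omega\zeta^{1/2}.
\end{equation*}
We write $T_1=T_1'+T_1''$ accordingly.

\textit{The bounded part.} By Lemmas \ref{lem_K} and \ref{lem_e}(a),
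\begin{equation*}
\big|(K_{\theta(y)}+\tfrac12)(D)F(x)\big|\lesssim e(x)+d(\theta(x),\theta(y)).
\end{equation*}
Moreover, $q$ has size $C_b$ and $\mean{|q(D)F|^2}\le C_b\cE$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_bounded}
\mean{T_1'}_*\le-\tfrac12\sum_kqS+C_b\,\cE^{1/2}(\cD+\cV)^{1/2}+C_b\,t^6\beta.
\end{equation}

\textit{The unbounded part.} Here we prove a G\aa rding inequality. Fix $y$. By \eqref{eq_delta}, there is a smooth function $P\ge\frac1{20}$, with bounded derivatives, that equals $-K_{\theta(y)}$ on the support of $\widetilde\zeta$. Put $\gamma=(\Phi P)^{1/2}\rho$. Then $-T_1''(y)=Q_p[F](y)$, where
\begin{align*}
p(k,k')&=\Phi(k)\rho(k)^2P(k')\\
&=\gamma(k)\gamma(k')\Big(\frac{\Phi(k)P(k')}{\Phi(k')P(k)}\Big)^{1/2}+\Phi(k)\rho(k)\big(\rho(k)-\rho(k')\big)P(k').
\end{align*}
For $n\ge1$, the derivatives of $\log(\Phi/P)$ of order $n$ are $O(t^n)$. So, for $|k-k'|\le2/L$, the square root differs from 1 by a symbol of size $C/A$. By Lemma \ref{lem_symbol}(b), for large $A$ the first term contributes a real part of at least $\frac12\chi*|\gamma(D)F|^2$.

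The quotient $(s/(\Phi P))^{1/2}$ extends from $\{s\ge b\}$ to a symbol of size $Cb^{1/2}e^{-b/2}$. By Lemma \ref{lem_symbol}(a), we can therefore fix $b$, independently of $A$, such that
\begin{equation*}
\tfrac12\,\chi*|\gamma(D)F|^2\ge\chi*|(s^{1/2}\rho)(D)F|^2.
\end{equation*}
The right side does not involve $\theta(y)$. It is $O(t^7)$, and its mean is $\sum s\omega^2\zeta S$.

The second term of $p$ is supported in two separate regions. In the first, $s(k)$ and $s(k')$ lie in $[b-1,b+3]$. There the term has size $C_b/A$, and $F$ may be cut off smoothly to $b-2\le s\le b+4$. After this cutoff its mean square is at most $\cE$. In the second region, $|k|,|k'|\le R-\delta/2$. There $\widehat F=e^{-s/2}\widehat v$, and the term times $e^{-(s(k)+s(k'))/2}$ has size $O(1)$. Lemma \ref{lem_symbol}(b) now gives
\begin{equation}\label{eq_unbounded}
\mean{T_1''}_*\le-\sum_ks\omega^2\zeta S+\frac{C_b}A\,\cE+C\cU+Ct^7\beta.
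\end{equation}

By \eqref{eq_convex}, we have $\frac12q+s\omega^2\zeta\ge\big(\frac12s+\frac16\min(s^2,|s|)\big)\zeta$. Add \eqref{eq_bounded} and \eqref{eq_unbounded}, and fix $A$ so large that also $C_b/A\le\frac1{48}$. The middle term of \eqref{eq_bounded} is at most $\frac1{48}\cE+C(\cD+\cV)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_main3}]
We add the bounds for $T_0$, $T_1$ and $T_2$ from Lemmas \ref{lem_reg}, \ref{lem_shell} and \ref{lem_low}, together with the bound for $\frac12t^{3/2}\cL$ from Lemma \ref{lem_low}. This yields
\begin{equation*}
\cT+\tfrac12\cM+\tfrac18\cE+\tfrac12t^{3/2}\cL+c\,t^8\beta\le C\big(\cD+\cV+t^{3/2}\cU+t^{15/2}\beta\big).
\end{equation*}
Now insert $\cU\lesssim e^{-ct}(\cT+\cD+\beta)$. For large $t$, the terms with $\cT$ and $\beta$ on the right are absorbed by those on the left.
\end{proof}

\section{Proof of Main Result}

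Let $t$ be large and suppose that $P_\alpha(X)\ge P_\alpha(\hex)$. We have to show that $X$ is a crystal.

\textit{First case: every unit disc contains at most $t^3$ points.} The First and Third Main Lemmas give
\begin{equation*}
c\,t\cD+\tfrac18\cE+(t^{3/2}-Ct)\cL\le C_1(\cD+\cV).
\end{equation*}
We apply the Second Main Lemma with $\eta=1/(8C_1)$ and obtain $c\,t\cD\le C_2\cD$. For $t>C_2/c$ this forces $\cD=0$. Hence $X$ is a crystal.

\textit{Second case: some unit disc $B(z,1)$ contains $n>t^3$ points.} We show that this is impossible. After passing to a sublattice, all non-zero periods have length at least 10. Replace the $n$ points, and their periodic copies, by the grid
\begin{equation*}
(z+\tfrac12\Z^2)\cap B(z,r),\qquad r=t\log n,
\end{equation*}
and its copies. For large $t$, this grid has fewer than $n$ points.

Let $u_{\rm old}$ and $u_{\rm new}$ be the sums of $\alpha e^{-\pi\alpha|x-x_j|^2}$ over the $n$ points and over the grid. If $|x-z|\le r/2$, then $u_{\rm new}(x)$ is close to 4. Otherwise, some grid point is within $|x-z|-r/3$ of $x$. Since $e^{\pi^2(r/3-1)^2/t}\ge n$, this point alone contributes at least $u_{\rm old}(x)$. Thus $u_{\rm new}\ge\min(1,u_{\rm old})$ everywhere. As $\alpha P_\alpha(\hex)<1$, the new configuration still has polarization at least $P_\alpha(\hex)$.

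Each such replacement lowers the number of points per period. After finitely many of them, every unit disc contains at most $t^3$ points, and the density is less than 1. We now add points periodically, one per period at a time, until the density is 1 again. Each new point is placed at the center of a disc of radius 2 that contains at most $4\pi$ points. Such a disc exists by averaging, and the bound $t^3$ is preserved.

The resulting configuration falls under the first case, so it is a crystal. But its polarization is strictly larger than $P_\alpha(\hex)$, because at least one point per period was added. This contradiction completes the proof of Theorem \ref{thm_main}. \qed

\section{General Configurations and Heat Kernels}\label{sec_cor}

\begin{proof}[Proof of Corollary \ref{cor_all}]
Let $\varepsilon>0$. For a square $Y$ of side $\ell$, let $Y'$ be the concentric square of side $\ell-2\sqrt\ell$. We average over the translates of $Y$ centered in $B(0,r)$ and let $r\to\infty$. In the upper limit, the average of $\#(X\cap Y)$ is at most $\ell^2$. Likewise, the average of
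\begin{equation*}
\sum_{x_j\notin Y}e^{-\pi\alpha\operatorname{dist}(x_j,Y')^2}
\end{equation*}
is at most the corresponding integral, which tends to 0 as $\ell\to\infty$. By Markov's inequality, for every large $\ell$ there is a square $Y$ for which $\#(X\cap Y)\le(1+\varepsilon)\ell^2$ and this sum is at most $\varepsilon$.

Add to $X\cap Y$ the $O(\ell^{3/2})$ points of $\frac12\Z^2$ within distance $2\sqrt\ell$ of $\partial Y$, and repeat the result periodically with cell $Y$. For large $\ell$, the new configuration has polarization at least $\min(1/\alpha,P_\alpha(X)-\varepsilon)$. After adding further points if necessary, its density $\rho$ lies in $[1,1+2\varepsilon]$. We rescale to density 1, and Theorem \ref{thm_main} gives
\begin{equation*}
\min\big(1/\alpha,\,P_\alpha(X)-\varepsilon\big)\le P_{\alpha/\rho}(\hex).
\end{equation*}
Let $\varepsilon\to0$ and recall that $P_\alpha(\hex)<1/\alpha$.
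\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_heat}]
Lift the points to the plane and dilate by $\sqrt N$. This gives a periodic configuration $X$ of density 1. With $\alpha=1/(4\pi\tau N)\le\alpha_0$, we have
\begin{equation*}
\frac1N\sum_{j=1}^Np_\tau(x-x_j)=\alpha\,\Theta_X(\sqrt N\,x;\alpha).
\end{equation*}
By Poisson summation, the series in the corollary is the value of $\alpha\Theta_{\hex}$ at a hole, which is $\alpha P_\alpha(\hex)$. The claim now follows from Theorem \ref{thm_main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bae} A.~Baernstein II. A minimum problem for heat kernels of flat tori. In \textit{Extremal Riemann Surfaces}, Contemp. Math. 201, pages 227--243. Amer. Math. Soc., 1997.

\bibitem{BF} L.~B\'etermin and M.~Faulhuber. Maximal theta functions -- universal optimality of the hexagonal lattice for Madelung-like lattice energies. \textit{J. Anal. Math.}, 149(1):307--341, 2023.

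\bibitem{BFS} L.~B\'etermin, M.~Faulhuber, and S.~Steinerberger. A variational principle for Gaussian lattice sums. arXiv:2110.06008.

\bibitem{CCV} A.~Cohen, H.~Cohn, and M.~Viazovska. The stealthiest particle configurations in 8 and 24 dimensions. arXiv:2609.03121.

\bibitem{CE} H.~Cohn and N.~Elkies. New upper bounds on sphere packings I. \textit{Ann. of Math.}, 157(2):689--714, 2003.

\bibitem{CK} H.~Cohn and A.~Kumar. Universally optimal distribution of points on spheres. \textit{J. Amer. Math. Soc.}, 20(1):99--148, 2007.

\bibitem{CKMRV} H.~Cohn, A.~Kumar, S.~D.~Miller, D.~Radchenko, and M.~Viazovska. Universal optimality of the $E_8$ and Leech lattices and interpolation formulas. \textit{Ann. of Math.}, 196(3):983--1082, 2022.

\bibitem{Fau} M.~Faulhuber. The polarization problem for the honeycomb structure. arXiv:2509.24687.

\bibitem{FP} M.~Faulhuber and P.~Petersen. Uniqueness of the hexagonal lattice's universal optimality. arXiv:2611.06278.

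\bibitem{FS} M.~Faulhuber and S.~Steinerberger. Maximal polarization for periodic configurations on the real line. arXiv:2305.01532.

\bibitem{HN} B.~I.~Halperin and D.~R.~Nelson. Theory of two-dimensional melting. \textit{Phys. Rev. Lett.}, 41:121--124, 1978.

\bibitem{HPS} D.~P.~Hardin, M.~Petrache, and E.~B.~Saff. Unconstrained polarization (Chebyshev) problems: basic properties and Riesz kernel asymptotics. arXiv:1902.08497.

\bibitem{Mon} H.~L.~Montgomery. Minimal theta functions. \textit{Glasgow Math. J.}, 30(1):75--85, 1988.

\bibitem{OA1} OpenAI. An atomic certificate for triangular-lattice universal optimality. Preprint, 26 September 2026, \url{https://github.com/openai/math}.

\bibitem{OA2} OpenAI. A sharp Fourier certificate for planar circle packing. Preprint, 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{Stein} E.~M.~Stein. \textit{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

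\bibitem{Theil} F.~Theil. A proof of crystallization in two dimensions. \textit{Comm. Math. Phys.}, 262(1):209--236, 2006.

\end{thebibliography}

\end{document}
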